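\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\M}{\mathcal M}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\hks}{h_{\rm KS}}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Entropy and bands of Ruelle resonances]{Entropy and the bands of Ruelle resonances for contact Anosov flows in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the high frequency Ruelle resonances of a $3$-dimensional contact Anosov flow, with any smooth real potential, lie in explicit sub-bands of the Faure--Tsujii bands. The contribution to either edge of any band of an invariant measure with Lyapunov exponent $\la$ and entropy $\hks<\la/2$ is moved inwards by $\la/2-\hks$. In particular, without potential, the first band is isolated as soon as $h_{\rm top}<\frac32\nu_{\min}$, however large the maximal expansion rate is. We obtain explicit polynomial resolvent bounds in all the gaps, and we show that our bound on the rightmost edge is optimal among bounds of its form.
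\end{abstract}

\maketitle

\section{Introduction}

This note concerns the position of the Ruelle resonances of a contact Anosov flow in dimension $3$. By the work of Faure--Tsujii \cite{FT}, at high frequency they lie in vertical bands whose edges are extremal ergodic averages. A single closed orbit can make all these bands overlap. We show that invariant measures of small entropy have less influence than this, and we obtain gaps for flows which are arbitrarily far from being pinched.

Let $\M$ be a closed connected $3$-manifold with a smooth contact form $\alpha$, whose Reeb field $X$ generates an Anosov flow $\varphi_t$. No orientability of the unstable and stable bundles $E_u,E_s$ is assumed. The Ruelle resonances are the poles of the meromorphic continuation of $(-X-s)^{-1}:C^\infty(\M)\to\mc D'(\M)$ from $\Re s>0$ to $\mathbb C$. The letter $\mu$ always denotes an invariant probability measure, with entropy $\hks(\mu)$ and mean unstable Lyapunov exponent $\la(\mu)$. The extremal expansion rates and the topological entropy are
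\[\nu_{\min}=\min_\mu\la(\mu),\qquad \nu_{\max}=\max_\mu\la(\mu),\qquad h_{\rm top}=\max_\mu\hks(\mu).\]
We put
\[\Delta(\mu):=\max\big(0,\tfrac12\la(\mu)-\hks(\mu)\big).\]

\begin{theo}\label{th1}
Let $I\subset\rr$ be a compact interval which meets none of the intervals
\[\Big[\min_\mu\big(-(k+\tfrac12)\la(\mu)+\Delta(\mu)\big),\ \max_\mu\big(-(k+\tfrac12)\la(\mu)-\Delta(\mu)\big)\Big],\qquad k=0,1,2,\dots\]
Then only finitely many resonances satisfy $\Re s\in I$, and for $N>\max(0,-\min I/\nu_{\min})$,
\[\|(-X-s)^{-1}\|_{H^N(\M)\to H^{-N}(\M)}=\mc O(|s|^{N+\frac12}),\qquad \Re s\in I,\ |s|\to\infty.\]
This applies in particular to every compact interval
\begin{equation}\label{gap}
I\subset\Big(-\tfrac32\nu_{\min},\,-\min\big(\tfrac12\nu_{\max},h_{\rm top}\big)\Big).
\end{equation}
\end{theo}

Ceki\'c--Guillarmou \cite{CG} treat $I\subset(-\frac12\nu_{\min},\infty)$ and $I\subset(-\nu_{\min},-\frac12\nu_{\max})$. The first region is due to Tsujii \cite{Ts}; see also \cite{NZ2}. The strongest earlier result we know is that of Faure--Tsujii \cite{FT}. It holds in all dimensions, and in dimension $3$ it gives the intervals above with $\Delta$ replaced by $0$. These leave no gap between bands once $\nu_{\max}\geq3\nu_{\min}$. In contrast, there are negatively curved surfaces with $\nu_{\max}/\nu_{\min}$ arbitrarily large for which the interval in \eqref{gap} contains $(-\frac32+\eps,-1-\eps)$; see the end of Section \ref{sec:proof}.

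Here is the plan of the proof. Let $h=|\Im s|^{-1}$. Propagation estimates reduce the problem to a neighborhood of the trapped set of size slightly larger than $h^{1/2}$. There we take the Taylor coefficients $v_0,v_1,\dots$ of a quasimode in the unstable direction. Since $E_u,E_s$ are $C^1$, they solve decoupled equations $v_k=Q_kv_k$ up to errors of size about $h^{1/2}$, for positive as well as negative times. Each $Q_k$ is a quantum map multiplied by a weight, and we let the weight depend holomorphically on a parameter. When the weight has modulus $1$, there is a bound on $Q_k^m$ with no loss in $h$. Taking absolute values of the kernel gives another bound, in terms of a topological pressure, with loss $h^{-1/2}$. The three lines theorem then yields $\|(1-Q_k)^{-1}\|=\mc O(h^{-\theta/2})$ for some $\theta<1$, which is just enough to absorb the errors.

The Taylor expansion normal to the trapped set is the mechanism of \cite{FT}. The use of unstable derivatives and the $h$-dependent regularization of $E_u$ come from \cite{Dy,FG,CG}. Our calculus is a semiclassical Heisenberg calculus, similar to that of \cite{Ch}. The pressure bound is an analogue of those in \cite{NZ1,Sc}. The threshold $\hks=\la/2$, and the idea of interpolating between unitarity and hyperbolic dispersion, appear in the entropy bounds for semiclassical measures \cite{AN,Ri}.

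Theorem \ref{th1} is the case $V=0$ of a statement with a real potential $V\in C^\infty(\M)$. Set $V_{\max}=\max_\mu\int Vd\mu$ and
\begin{gather*}
\gamma_k(\mu):=\int V\,d\mu-(k+\tfrac12)\la(\mu),\\
\beta_k^-:=\min_\mu\big(\gamma_k(\mu)+\Delta(\mu)\big),\qquad \beta_k^+:=\max_\mu\big(\gamma_k(\mu)-\Delta(\mu)\big).
\end{gather*}
The bands of \cite{FT} are $[\min\gamma_k,\max\gamma_k]\supset[\beta_k^-,\beta_k^+]$. We write $\mc H_h^N$ for the anisotropic Sobolev spaces used in \cite{CG}; see Section \ref{sec:aniso}.

\begin{theo}\label{th2}
Let $I$ be a compact interval disjoint from $\bigcup_{k\geq0}[\beta_k^-,\beta_k^+]$, and put $N_0:=\max(0,(V_{\max}-\min I)/\nu_{\min})$. Then $-X+V$ has only finitely many resonances with $\Re s\in I$. There is $\theta\in[0,1)$ such that for all $N>N_0$ and $\eps>0$,
\[\|(-X+V-s)^{-1}\|_{\mc H_h^N\to\mc H_h^N}=\mc O(h^{-N_0-\frac\theta2-\eps}),\qquad \Re s\in I,\quad h=|\Im s|^{-1}\to0.\]
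The same bound holds from $H^N(\M)$ to $H^{-N}(\M)$. One can take $\theta=0$ if $I$ meets none of the intervals $[\min\gamma_k,\max\gamma_k]$.
\end{theo}

In the two regions of \cite[Theorem 2]{CG}, with $\Re s$ bounded, this replaces the bounds $o(|s|)$ and $\mc O(|s|)$ by $o(|s|^{1/2})$ and $o(|s|)$. (Between their bands, Faure--Tsujii bound the resolvent uniformly, in a different norm.)

An edge of \cite{FT} is strictly improved exactly when every measure realizing it has $\hks<\la/2$. For each $k$, this is the case for both edges when $V$ lies in a $C^1$-open and dense set, because the extremal measures are then carried by closed orbits \cite[Theorem 2.2]{HLMXZ}.

The rightmost edge can be written $\beta_0^+=\mc B_{F_0}(X,V)$, where
\[\mc B_F(X,V):=\sup_\mu\Big(\int Vd\mu-\la(\mu)F\Big(\frac{\hks(\mu)}{\la(\mu)}\Big)\Big),\qquad F_0(d):=\max(\tfrac12,1-d).\]
The function $F_0$ cannot be improved.

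\begin{theo}\label{th3}
Let $F:[0,1]\to\rr$ be continuous and non-increasing, with $F>F_0$ at some point. There are a smooth contact Anosov flow on a closed $3$-manifold, a smooth real potential $V$ and a number $\sigma_1>\mc B_F(X,V)$ such that $-X+V$ has infinitely many resonances in $\Re s\geq\sigma_1$.
\end{theo}

We do not prove the analogous optimality for the other edges, and we do not claim that the edges are attained for a given flow.

\section{Anosov flows, pressure and anisotropic spaces}

\subsection{Dynamical preliminaries}
The bundles $E_u,E_s$ are $C^1$ \cite{HK}, and both are orientable on a double cover. Pull-back to this cover preserves the norms of Section \ref{sec:aniso} up to uniform constants, so we may assume that they are orientable. Let $U_-$ be a unit section of $E_u$ for a smooth metric, and let $U_+$ be the section of $E_s$ with $d\alpha(U_-,U_+)=1$. With $S_t\phi:=\int_0^t\phi\circ\varphi_{t'}\,dt'$, we have
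\[d\varphi_tU_\mp=\Lambda_t^{\pm1}\,U_\mp\circ\varphi_t,\qquad \Lambda_t=e^{S_tr},\qquad r\in C^1(\M),\qquad \la(\mu)=\int r\,d\mu.\]
Thus $\gamma_k(\mu)=\int W_k\,d\mu$ with $W_k:=V-(k+\frac12)r$. The entropy is affine and upper semicontinuous, and the pressure is $\Pr(\phi)=\max_\mu(\hks(\mu)+\int\phi\,d\mu)$.

\begin{lemm}\label{minimax}
Let $\psi\in C^0(\M)$ satisfy $\int\psi\,d\mu<\Delta(\mu)$ for all $\mu$. Then $\Pr(\psi/\theta-r/2)<0$ for some $\theta\in(0,1)$. If $\int\psi\,d\mu<0$ for all $\mu$, this holds for all small $\theta>0$.
\end{lemm}
\begin{proof}
The function $g(\mu,\theta)=\int\psi\,d\mu+\theta(\hks(\mu)-\frac12\la(\mu))$ is affine in each variable and upper semicontinuous in $\mu$. The hypothesis says that $\max_\mu\min_{\theta\in[0,1]}g<0$. By the minimax theorem, $\max_\mu g(\mu,\theta)<0$ for some $\theta\in[0,1]$; in the second case $\theta=0$ works. This maximum is continuous in $\theta$ and equals $\theta\Pr(\psi/\theta-r/2)$ for $\theta>0$.
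\end{proof}

A \emph{$u$-curve} is a $C^1$ curve tangent to a fixed narrow cone around $E_u$. Fix $\ell_0\in(0,1)$ so small that the endpoints of any arc of length $\ell\leq\ell_0$ in a forward image of a $u$-curve are at distance at least $\ell/2$.

\begin{lemm}\label{curves}
Let $\phi\in C^0(\M)$ with $\Pr(\phi)=-3c<0$. For every large $T$ there is a $C^1$-neighborhood $\mc N$ of $\varphi_T$ such that, for all $f_1,f_2,\ldots\in\mc N$, all $u$-curves $\Gamma$ of length at most $\ell_0$ and all $m\geq0$,
\[\int_\Gamma\ \prod_{l=0}^{m-1}e^{S_T(\phi+r)}\big(f_l\circ\dots\circ f_1(x)\big)\,d\ell(x)\leq e^{-cTm}.\]
\end{lemm}
\begin{proof}
Let $K_m$ be the supremum of these integrals, so that $K_0\leq1$. For $T$ large and $\mc N$ small, $f_1\Gamma$ is a $u$-curve and $f_1$ stretches $\Gamma$ by at least $\Lambda_T/C$, with $C$ independent of $T$. Cut $f_1\Gamma$ into consecutive arcs $\Gamma_i$ of length $\ell_0$, the last one possibly shorter. Let $x_i$ maximize $S_T\phi$ on the part of $\Gamma$ mapped to $\Gamma_i$. The integral is then at most $CK_{m-1}\sum_ie^{S_T\phi(x_i)}$.

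If $|i-j|\geq2$, the image under $\varphi_T$ of the arc from $x_i$ to $x_j$ has length at least $\ell_0/2$. So for some $t\in[0,T]$ its image under $\varphi_t$ has length in $[\ell_0/2,\ell_0]$. The $x_i$ with $i$ of a given parity are therefore $(T,\ell_0/4)$-separated. The definition of pressure by separated sets gives $\sum_ie^{S_T\phi(x_i)}\leq2e^{-2cT}$ for large $T$. Hence $K_m\leq e^{-cT}K_{m-1}$.
\end{proof}

Reversing time, the same holds for $s$-curves, maps near $\varphi_{-T}$ and the weight $e^{S_T(\phi+r)}\circ\varphi_{-T}$.

\subsection{Anisotropic spaces and standard estimates}\label{sec:aniso}
Let $\mc H=\mc H_h^N$ be the Faure--Sj\"ostrand space \cite{FS}, denoted $\mc H_h^{NG}$ in \cite[Section 2.2]{CG}, built from an even escape function. The inclusions $H_h^N\subset\mc H\subset H_h^{-N}$ are uniformly bounded. Unlabelled norms of functions on $\M$ refer to $L^2(\alpha\wedge d\alpha)$. By complex conjugation, it suffices to consider
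\[P:=-X+V-s,\qquad s=\sigma-i/h,\qquad \sigma\in I.\]
If $Pu=f$, then for all $t\in\rr$,
\begin{equation}\label{duhamel}
u=\mc L_tu-\int_0^t\mc L_{t'}f\,dt',\qquad \mc L_t:=e^{tP}=e^{it/h}\varphi_{-t}^*\,e^{S_t(V-\sigma)}.
\end{equation}
On $T^*\M$ we use the fiber coordinates $\eta=(\xi(U_-),\xi(U_+),\xi(X)-1)$, with $|\eta|=\max|\eta_i|$. The principal symbol of $hP$ is $-i\eta_3$. The symplectic lift $\Phi_t$ of the flow maps $(x,\eta)$ to $(\varphi_tx,\Lambda_t(x)^{-1}\eta_1,\Lambda_t(x)\eta_2,\eta_3)$.

We use the following known facts. The first is \cite[Proposition 2.1]{CG}. The two estimates are the elliptic, propagation and radial estimates \cite[Theorems E.33, E.47, E.52, E.54]{DZ}, combined as in the proof of \cite[Lemma 3.3]{CG}.

\begin{prop}\label{standard}
Let $N>N_0$. Then $P$ is Fredholm of index $0$ from $\{u\in\mc H\,|\,Pu\in\mc H\}$ to $\mc H$, and it is invertible unless $s$ is a resonance. Let $A,B\in\Psi_h^{\rm comp}(\M)$, with $A$ elliptic on $\{\eta=0\}$ and ${\rm WF}_h(B)\cap\{\eta_1=\eta_3=0\}=\emptyset$. For small $h$, uniformly in $\sigma\in I$,
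\[\|u\|_{\mc H}\leq C\|Au\|+C\|Pu\|_{\mc H},\qquad \|Bu\|\leq C\|Pu\|_{\mc H}+\mc O(h^\infty)\|u\|_{\mc H}.\]
\end{prop}

\section{Localization of quasimodes near the trapped set}

Fix $N_2>N_0$ and a small $\eps_0>0$. For $u$ in the domain of $P$, set
\[R:=h^{-\eps_0},\qquad \rho:=R\sqrt h,\qquad \mathsf F:=\|Pu\|_{\mc H}+h^{N_2+2}\|u\|_{\mc H},\qquad \mathsf E:=\rho^{-N_2}\mathsf F.\]
We use the usual calculus $\Psi_\delta^{\rm comp}$ of compactly supported symbols which lose $h^{-\delta}$ per derivative \cite[Chapter 4]{Zw}. We take $\delta=\frac12(1-\eps_0)<\frac12$, so that $h^\delta\ll\rho$.

For a subset $E$ of a fixed compact set in $T^*\M$, let $\Pi_E$ quantize a symbol with values in $[0,1]$, equal to $1$ on the $h^\delta$-neighborhood of $E$ and supported in the $Ch^\delta$-neighborhood. Its seminorms can be bounded independently of $E$. Write $\|u\|_E:=\|\Pi_Eu\|$. If $E_1,\dots,E_k$ cover a $c\rho$-neighborhood of $E$, a partition of unity gives $\|u\|_E\leq C\sum\|u\|_{E_i}+C\mathsf F$. We use this without further mention.

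\begin{lemm}\label{local}
For every $c_0>0$ there is $C$ such that, for small $h$ and $\rho\leq a\leq\frac14$,
\begin{align}
\|u\|_{\{\max(|\eta_1|,|\eta_3|)\geq c_0\rho,\ |\eta|\leq1/2\}}&\leq C\mathsf E,\label{in}\\
\|u\|_{\{|\eta|\leq a\}}&\leq C(a/\rho)^{N_2}\big(\|u\|_{\{|\eta|\leq c_0\rho\}}+\mathsf E\big).\label{out}
\end{align}
\end{lemm}
\begin{proof}
Fix $N_1\in(N_0,N_2)$. All the averages $\int(V-\sigma-N_1r)d\mu$ are negative, so $e^{S_T(V-\sigma)}\leq\Lambda_T^{N_1}$ for large $T$. Let $\M_l=\{2^l\leq\Lambda_T<2^{l+1}\}$, where $l$ runs over the integers for which this set is nonempty, and let $p_l=2^{1+(l+1)N_1}$. Fix $T$ so large that all these $l$ are at least $3$ and
\begin{equation}\label{half}
\sum_lp_l\,2^{-(l-1)N_2}\leq\tfrac12.
\end{equation}
Suppose that a $c\rho$-neighborhood of $\Phi_{-T}(E)$ is covered by a set $E_*$ and by the parts of sets $E_l$ lying over $\M_l$. By coordinate invariance of the calculus and a partition of unity,
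\[\varphi_T^*\Pi_E\varphi_{-T}^*e^{S_T(V-\sigma)}=\sum_lB_l\Pi_{E_l}+B_*\Pi_{E_*}+\mc O(h^\infty),\qquad \|B_l\|\leq p_l,\quad\|B_*\|\leq C.\]
With \eqref{duhamel}, this gives
\begin{equation}\label{step}
\|u\|_E\leq\sum_lp_l\|u\|_{E_l}+C\|u\|_{E_*}+C\mathsf F.
\end{equation}

Let $J(a)=\|u\|_{\{|\eta_1|\geq a,\,|\eta|\leq1\}}$, with $J(a)=0$ for $a>1$. Apply \eqref{step} with $E_*$ a fixed compact subset of $\{\max(|\eta_1|,|\eta_3|)\geq1\}$, where Proposition \ref{standard} controls $u$. We get
\[J(a)\leq\sum_lp_lJ(2^{l-1}a)+C\mathsf F,\qquad c_0\rho/2\leq a\leq1.\]
By \eqref{half}, the supremum of $a^{N_2}J(a)$ over this range is at most $C\mathsf F$. For $E=\{|\eta_3|\geq c_0\rho/2,\ |\eta|\leq1\}$, the elliptic parametrix construction gives $\Pi_E=B\,hP+\mc O(h^\infty)$ with $B\in\rho^{-1}\Psi_\delta^{\rm comp}$, since each step gains $h^{1-\delta}/\rho=R^{-3/2}$. Thus $\|u\|_E\leq C\mathsf F$, and \eqref{in} follows.

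Now let $J'(a)=\|u\|_{\{|\eta_2|\leq a,\ |\eta_1|,|\eta_3|\leq c_0\rho/2\}}$. Apply \eqref{step} with $E_*$ the set in \eqref{in}, for $c_0/2$ in place of $c_0$:
\[J'(a)\leq\sum_lp_lJ'(2^{1-l}a)+C\mathsf E,\qquad c_0\rho/2\leq a\leq\tfrac12.\]
For smaller $a$ we have $J'(a)\leq C\|u\|_{\{|\eta|\leq c_0\rho\}}+C\mathsf F$. By \eqref{half}, the supremum of $(a/\rho)^{-N_2}J'(a)$ over the displayed range is at most $C(\|u\|_{\{|\eta|\leq c_0\rho\}}+\mathsf E)$. Together with \eqref{in}, this proves \eqref{out}.
\end{proof}

\section{Heisenberg calculus and an interpolation estimate}

From now on, the exponent $C$ in an expression $R^C$ may change from line to line but is \emph{independent of $\eps_0$}. We fix an even function $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$.

\subsection{Regularization and operator valued symbols}
Mollifying at scale $\rho$, we obtain smooth sections $U_\pm^h$ of $\ker\alpha$ with
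\[d\alpha(U_-^h,U_+^h)=1,\qquad \|U_\pm^h-U_\pm\|_{C^0}=\mc O(\rho),\qquad \|U_\pm^h\|_{C^k}=\mc O(\rho^{1-k})\quad(k\geq1).\]
To this frame at $x$ we attach a chart $\kappa_x$, defined on a fixed ball of $\rr^3$, such that
\begin{equation}\label{chart}
\kappa_x(0)=x,\qquad d\kappa_x(0)=(U_-^h,U_+^h,X),\qquad \kappa_x^*\alpha=\alpha_0:=dw_3+\tfrac12(w_1dw_2-w_2dw_1).
\end{equation}
It depends smoothly on the point and the frame (see Appendix \ref{app}). In particular, $x\mapsto\kappa_x(w)$ is $\mc O(|w|)$-close to the identity in $C^1$.

Let $Z=(D_y,-y,\tau)$, where $D_y=-i\partial_y$ acts on $L^2(\rr_y)$ and $\tau\in\rr$ is a parameter. One should think of $Z$ as $\eta/\sqrt h$, so that $\partial_y$ is a rescaled unstable derivative. A \emph{symbol} is a family of operators on $L^2(\rr_y)$ of the form
\[A(x,\tau)=\int_{\rr^3}k_A(x,w)e^{iw\cdot Z}dw,\qquad |w^a\partial_w^b\nabla_x^ik_A|\leq C_{ab}R^{C+|a|+|b|}\quad(i=0,1),\]
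with $C$ independent of the multi-indices $a,b$. The Schwartz kernel of $A$, as a function of $(y,y',\tau)$, is obtained from $k_A$ by a partial Fourier transform and a linear change of variables. So it is equivalent to impose bounds of this form on the Schwartz kernel, and products of symbols are symbols. For $b\in C_c^\infty(\rr^3)$, the Weyl operator $b_R:=b^{\rm w}(Z/R)$ is a symbol. We define
\[\Op(A)v(x):=\int_{\rr^3}\chi(|w|/R^2)\,k_A(x,w)\,e^{-iw_3/\sqrt h}\,v\big(\kappa_x(\sqrt h\,w)\big)\,dw.\]
We write $B\equiv B'$ if $\|B-B'\|_{L^2\to L^2}=\mc O(R^C\sqrt h)$, and we put $\mc D_\Lambda F(y)=\Lambda^{-1/2}F(y/\Lambda)$. The next statement is proved in Appendix \ref{app}.

\begin{prop}\label{calc}
Let $A,B$ be symbols.
\begin{itemize}
\item[1.] $\|\Op(A)\|\leq C_0\sup_{x,\tau}\|A(x,\tau)\|+\mc O(R^C\sqrt h)$, with $C_0$ independent of $A$ and $\eps_0$.
\item[2.] $\Op(A)\Op(B)\equiv\Op(AB)$, and $[\Op(A),a]\equiv0$ for $a$ bounded in $C^1(\M)$.
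\item[3.] If $A$ does not depend on $x$, then $\Op(A)\varphi_{-t}^*\equiv\varphi_{-t}^*\Op(\mc D_{\Lambda_t}^{-1}A\mc D_{\Lambda_t})$ for each fixed $t\in\rr$.
\item[4.] $\Op(b_R)\in\Psi_\delta^{\rm comp}$. If $b=0$ (resp.\ $b=1$) near a closed set $S$, this operator is microlocally equal to $0$ (resp.\ $1$) on $\{\eta/\rho\in S\}$.
\end{itemize}
\end{prop}

\subsection{Interpolation between unitarity and pressure}
Let $g(y)=\pi^{-1/4}e^{-y^2/2}$, and define a symbol of norm at most $1$ by
\[G_t(x,\tau)F:=\chi(\tau/2R)\,\langle F,g\rangle\,\mc D_{\Lambda_t(x)}^{-1}g.\]
For $t$ of either sign, write $\bar S_t\psi:={\rm sgn}(t)S_t\psi$ for the unoriented integral of $\psi$ along the orbit between the times $0$ and $t$.

\begin{prop}\label{interp}
Let $\psi\in C^0(\M)$ and $\theta\in(0,1)$ satisfy $\Pr(\psi/\theta-r/2)<0$. Fix $t=\pm T$ with $T$ large enough. For small $h$ and any function $a$ with $|a|\leq e^{\bar S_t\psi}$, the operator $Q=\varphi_{-t}^*\,a\Op(G_t)$ satisfies
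\[\|(1-Q)^{-1}\|_{L^2\to L^2}\leq Ch^{-\theta/2}.\]
\end{prop}
\begin{proof}
Consider the holomorphic family
\[Q(z):=\varphi_{-t}^*\,a\,e^{(z/\theta-1)\bar S_t\psi}\Op(G_t),\qquad Q(\theta)=Q.\]
It is bounded on $0\leq\Re z\leq1$, and $\|Q(z)\|\leq2C_0$ for $\Re z=0$ by Proposition \ref{calc}. We now estimate its powers for $\Re z=1$.

\emph{Step 1: a positive majorant.} Put $\ell_1=(1+\Lambda_t^{-2})^{1/2}$ and $\ell_2=(1+\Lambda_t^2)^{1/2}$, so that $\ell_1\ell_2\leq2e^{\bar S_tr}$. A Gaussian integral gives
\[|k_{G_t}(x,w)|=c\,(\ell_1\ell_2)^{-1/2}\,e^{-w_1^2/2\ell_1^2-w_2^2/2\ell_2^2}\,R\,|\hat\chi(2Rw_3)|.\]
This is bounded by an absolute constant times
\begin{equation}\label{major}
(\ell_1\ell_2)^{-1/2}R\,\langle w_1/\ell_1\rangle^{-2}\langle w_2/\ell_2\rangle^{-2}\langle Rw_3\rangle^{-2}.
\end{equation}
Let $dp(w)$ be the measure $\prod_i\pi^{-1}\langle w_i\rangle^{-2}dw_i$ restricted to the cube $|w_i|\leq3R^3$; its mass is at most $1$. For $w$ in this cube, the maps
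\[j_w(x):=\kappa_x\big(\sqrt h\,(\ell_1(x)w_1,\ell_2(x)w_2,w_3/R)\big)\]
tend to the identity in $C^1$ as $h\to0$, uniformly in $w$. By \eqref{major},
\[|\Op(G_t)v|,\ |\Op(G_t)^*v|\ \leq\ C_1e^{\frac12\bar S_tr}\int|v|\circ j_w\,dp(w),\]
with $C_1$ independent of $T$. For the adjoint, we use that the charts preserve volume and that $\kappa_{x'}^{-1}(x)=-\kappa_x^{-1}(x')+\mc O(R^Ch)$ on the support of the kernel. Exchanging $x$ and $x'$ therefore changes the even function \eqref{major} by a factor at most $2$.

With $\phi=\psi/\theta-r/2$, we obtain $|Q(z)v|\leq2C_1\mc T|v|$ and $|Q(z)^*v|\leq2C_1\mc T'|v|$, where
\[\mc Tb=\big(e^{\bar S_t(\phi+r)}\circ\varphi_{-t}\big)\int b\circ j_w\circ\varphi_{-t}\,dp(w),\qquad \mc T'b=e^{\bar S_t(\phi+r)}\int b\circ\varphi_t\circ j_w\,dp(w).\]

\emph{Step 2: the pressure bound.} Suppose that $t=T$. By Fubini's theorem and Lemma \ref{curves} for the reversed flow, the integral of $\mc T^{m-1}1$ over any $s$-curve of length at most $\ell_0$ is at most $e^{-cT(m-1)}$. For fixed $x,w_1,w_3$, the map $w_2\mapsto j_w(\varphi_{-T}x)$ parametrizes such a curve with speed at least $\sqrt h/C$. Integrating first in $w_2$, we find
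\[\mc T^m1=\mc T(\mc T^{m-1}1)\leq C_Th^{-1/2}e^{-cTm}.\]
The same bound holds for $(\mc T')^m1$, using the $u$-curves $w_1\mapsto\varphi_T(j_w(x))$. For $t=-T$, exchange $u$-curves with $s$-curves and $w_1$ with $w_2$. Schur's test now gives
\[\|Q(z)^m\|\leq C_Th^{-1/2}(2C_1e^{-cT})^m,\qquad \Re z=1,\quad m\geq1.\]

\emph{Step 3.} By the three lines theorem,
\[\|Q^m\|\leq C_T^\theta h^{-\theta/2}\big((2C_0)^{1-\theta}(2C_1e^{-cT})^\theta\big)^m.\]
For $T$ large the last bracket is at most $\frac12$, and we sum the Neumann series.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $u$ be in the domain of $P$ and put $v:=\Pi_{\{|\eta|\leq R\rho\}}u$. For $b\in C_c^\infty(\rr^3)$ and fixed $t$, item 4 of Proposition \ref{calc} shows that $\Op(b_R)\mc L_t(u-v)=\mc O(h^\infty)\|u\|_{\mc H}$. Hence \eqref{duhamel}, \eqref{in} and \eqref{out} give
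\begin{align}
\|\Op(b_R)(v-\mc L_tv)\|&\leq C\mathsf E,\label{v1}\\
\|\Op(b_R)v\|&\leq C\mathsf E&&\text{if $b=0$ near $\{0\}\times\rr\times\{0\}$},\label{v2}\\
\|v\|&\leq CR^{N_2}(\|\Op(b_R)v\|+\mathsf E)&&\text{if $b=1$ near $0$}.\label{v3}
\end{align}
Let $\mathsf R$ denote any quantity $\mc O(R^C(\mathsf E+\sqrt h\|v\|))$, and write $v'\approx v''$ if $\|v'-v''\|\leq\mathsf R$. For an integer $m$ chosen below, define
\[\Xi:=\chi(D_y/R)\chi(\tau/R),\qquad A_kF:=(\partial_y^k\Xi F)(0)\,g\quad(0\leq k<m),\qquad A_m:=\chi(y/R)\partial_y^m\Xi.\]
The $A_k$, $0\leq k\leq m$, are symbols, and we put $v_k:=\Op(A_k)v$.

\emph{Step 1: the equations.} The cutoffs in $y/R$ and $D_y/R$ belong to the semiclassical calculus on $\rr$ with parameter $R^{-2}$. Let $b'\in C_c^\infty(\rr^3;[0,1])$ equal $1$ on $[-3,3]^3$. Then $A_kb'_R$ and $b'_RA_k$ equal $A_k$ up to $\mc O(h^\infty)$ in norm. By \eqref{v1} and Proposition \ref{calc},
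\[v_k\approx\mc L_t\Op(\mc D_\Lambda^{-1}A_k\mc D_\Lambda)v,\qquad \Lambda=\Lambda_t.\]
With $\Xi_\Lambda=\chi(D_y/\Lambda R)\chi(\tau/R)$, we compute for $k<m$
\[\mc D_\Lambda^{-1}A_k\mc D_\Lambda F=\Lambda^{-k-\frac12}(\partial_y^k\Xi_\Lambda F)(0)\,\mc D_\Lambda^{-1}g,\qquad \mc D_\Lambda^{-1}A_m\mc D_\Lambda=\Lambda^{-m}\chi(\Lambda y/R)\partial_y^m\Xi_\Lambda.\]
The multiplier $\Xi_\Lambda-\Xi$ is supported where $|D_y|$ is comparable to $R$. Replacing $\Xi_\Lambda$ by $\Xi$ thus changes these expressions by symbols $A$ such that $A=Ab_R+\mc O(h^\infty)$ for some $b$ as in \eqref{v2}. For those, $\Op(A)v\approx0$. Consequently
\begin{align}
v_k&\approx e^{it/h}\varphi_{-t}^*\,e^{S_t(W_k-\sigma)}\Op(G_t)v_k&&\text{for $k<m$ and each fixed $t\in\rr$},\label{eqk}\\
v_m&\approx\mc L_t\Op\big(\Lambda_t^{-m}\chi(\Lambda_ty/R)b'_R\big)v_m&&\text{if $\Lambda_t\geq2$ on $\M$}.\label{eqm}
\end{align}

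\emph{Step 2: estimates for the $v_k$.} Fix $t$ with $\Lambda_t\geq2$. Then fix $m$ such that $2^{1-m}C_0\|\mc L_t\|\leq\frac12$ for all $\sigma\in I$; this choice is independent of $\eps_0$. By \eqref{eqm} and item 1 of Proposition \ref{calc}, $\|v_m\|\leq\mathsf R$.

Let $k<m$. If $\beta_k^+<\min I$, put $\psi=W_k-\min I$ and take $t>0$ in \eqref{eqk}. Otherwise $\max I<\beta_k^-$; then put $\psi=\max I-W_k$ and take $t<0$. In both cases $S_t(W_k-\sigma)\leq\bar S_t\psi$, and $\int\psi\,d\mu<\Delta(\mu)$ for all $\mu$. Lemma \ref{minimax} provides $\theta_k\in(0,1)$, and Proposition \ref{interp} yields
\[\|v_k\|\leq h^{-\theta/2}\mathsf R,\qquad \theta:=\max_{k<m}\theta_k<1.\]
If $I$ avoids all the intervals $[\min\gamma_k,\max\gamma_k]$, we can take $\theta$ arbitrarily small.

\emph{Step 3: conclusion.} For $|y|\leq R$, Taylor's formula reads
\[\Xi F(y)=\sum_{k<m}\frac{y^k}{k!}\langle A_kF,g\rangle+\int_0^y\frac{(y-y')^{m-1}}{(m-1)!}A_mF(y')\,dy'.\]
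So $\chi(2y/R)\Xi=\sum_{k\leq m}K_kA_k$, where the operators $K_k$ are independent of $(x,\tau)$ and have norm $\mc O(R^C)$. Take $b$ supported in $(-\frac12,\frac12)^3$ and equal to $1$ near $0$. Then
\[b_R=\sum_{k\leq m}(b_RK_kb'_R)A_k+\mc O(h^\infty),\]
and each $b_RK_kb'_R$ is a symbol, as one sees from its Schwartz kernel. By \eqref{v3}, Proposition \ref{calc} and Step 2,
\[\|v\|\leq CR^Ch^{-\theta/2}\big(\mathsf E+\sqrt h\|v\|\big).\]
Since $\theta<1$, the last term can be absorbed if $\eps_0$ is small. Proposition \ref{standard} and \eqref{out} with $a=\frac14$ now give
\[\|u\|_{\mc H}\leq C\rho^{-N_2}(\|v\|+\mathsf E)\leq Ch^{-N_2-\frac\theta2-C\eps_0}\big(\|Pu\|_{\mc H}+h^{N_2+2}\|u\|_{\mc H}\big).\]
We absorb the last term again. Thus $P$ is injective, hence invertible, for small $h$. The stated bound follows by choosing first $N_2$ close to $N_0$ and then $\eps_0$ small. The bound from $H^N$ to $H^{-N}$ follows from the inclusions in Section \ref{sec:aniso}.
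\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Take $V=0$. For \eqref{gap}, note that $\beta_k^+\leq-\frac32\nu_{\min}$ for $k\geq1$, while $\beta_0^-=-\max_\mu\min(\frac12\la(\mu),\hks(\mu))$.
\end{proof}

We now give the surfaces announced in the introduction. Start from a closed hyperbolic surface with a collar $dy^2+\cosh^2y\,dx^2$. Given $A,\eps>0$, replace $\cosh y$ by $\cosh y+\psi(y)$, where $\psi$ is even, supported in the collar, and satisfies
\[|\psi|\leq\eps,\qquad \psi''\geq-\eps,\qquad \psi(0)=0,\qquad \psi''(0)=A^2.\]
Such a $\psi$ is obtained by integrating twice a very narrow bump of height $A^2$ and cutting off. The curvature is at most $-1+\mc O(\eps)$, and it equals $-1-A^2$ on the closed geodesic $y=0$. Hence $\nu_{\min}\geq1-\mc O(\eps)$ and $\nu_{\max}\geq A$. The metric has changed by $\mc O(\eps)$ in $C^0$, and $h_{\rm top}$ is the volume growth rate of the universal cover \cite{Ma}. Thus $h_{\rm top}=1+\mc O(\eps)$.

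\section{Optimality of the rightmost edge}

We first build a horseshoe whose periods are almost in phase at a sequence of frequencies. Its arithmetic imitates the open baker's maps of Dyatlov--Jin \cite{DJ} which nearly saturate the pressure bound. For the creation of affine horseshoes by $C^1$-small perturbations, see \cite{ACW}.

\subsection{An arithmetic horseshoe}

\begin{lemm}\label{horseshoe}
Let $0<d<\frac12$, let $L$ be a large integer and $M=\lceil L^{1/d}\rceil$. On some closed analytic $3$-manifold there are a $2$-Gevrey contact form $\alpha'$ with Anosov Reeb flow, a locally maximal compact invariant set $\Omega$ and an analytic closed $1$-form $\vartheta$ with the following properties.
\begin{itemize}
\item[1.] The flow on $\Omega$ is a suspension of the full shift on $L$ letters, with roof function $\log M+\mc O(1)$ as $L\to\infty$.
\item[2.] The closed orbit coded by a word $w$ of length $n$ has multipliers $M^{\pm n}$, and $\oint\vartheta=n$ along it.
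\item[3.] For an unbounded sequence of $\omega>0$, the periods $T_w$ satisfy $\big|\sum_{|w|=n}e^{-i\omega T_w}\big|\geq(L/2)^n$ for all $n\geq1$.
\end{itemize}
\end{lemm}
\begin{proof}
Fix a small absolute constant $\eps_1$ and put $q=\lfloor L^{1/2}M^{1/4}\rfloor$. Then $L/q\to0$ and $q^2/M\to0$ as $L\to\infty$.

\emph{Step 1: a surface.} In the upper half-plane, let $o=i$ and $\gamma_0(z)=Mz$. For $1\leq j\leq L$, let $g_j$ be the rotation about $o$ of angle $\eps_1j/L$, and let $g_{L+1}$ be the rotation of angle $\pi/2$. Put $\gamma_j=g_j\gamma_0g_j^{-1}$. The half-planes of points closer to $\gamma_j^{\pm1}o$ than to $o$ are seen from $o$ under angles $\mc O(M^{-1/2})\ll\eps_1/L$. Hence $\gamma_1,\dots,\gamma_{L+1}$ freely generate a Schottky group, whose Dirichlet domain at $o$ is the complement of these half-planes.

The ball $B(o,\frac12)$ lies in the convex hull of the limit set and embeds in the convex core. Let $\Sigma$ be the double of the convex core, a closed hyperbolic surface. Folding $\Sigma$ onto the core and sending every generator to $1$ defines a class in $H^1(\Sigma;\zz)$. Let $\vartheta$ be the pull-back to $S\Sigma$ of its harmonic representative.

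On the space of geodesics, with the symplectic form induced by $d\alpha$, write the backward and forward endpoints as $b$ and $-1/a$. The form is $\pm2(1+ab)^{-2}da\wedge db$, so $(x,y)=\sqrt{2/(1+ab)}\,(a,\pm b)$ are Darboux coordinates. Call their composition with $g_j^{-1}$ the \emph{$j$-th chart}, for $j\leq L$. In this chart, $\gamma_j^{-1}$ acts by $(x,y)\mapsto(Mx,y/M)$.

Identify a small fixed neighborhood $S$ of the axis of $\gamma_0$ with a transversal disc, and take a fixed flow box $S\times[0,t_0]$ over $B(o,\frac14)$. If $z$ and $\gamma_j^{-1}z$ lie in $S$, the orbit of $z$ in $S\Sigma$ first returns to the box at $\gamma_j^{-1}z$, after a time $\log M+\mc O(1)$. Indeed, its lift stays in the convex hull and close to the segment $[o,\gamma_jo]$. This segment is covered by the Dirichlet domains of its two endpoints, so it is at distance at least $\frac12\log M$ from all other points in the orbit of $o$.

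\emph{Step 2: a perturbation.} For $j,k\leq L$, let $z_{jk}$ be the geodesic from the repelling point of $\gamma_j$ to the attracting point of $\gamma_k$. These points of $S$ are centers of disjoint discs of radius $c\eps_1/L$. The coordinates of $z_{jk}$ are $(a_{jk}+\mc O(1/q),0)$ in the $j$-th chart and $(0,b_{jk}+\mc O(1/q))$ in the $k$-th chart, for some $a_{jk},b_{jk}\in q^{-1}\zz$ of size $\mc O(\eps_1)$.

Consider the symplectic map which reads $(x,y)\mapsto(x-a_{jk},y+b_{jk})$ from the $j$-th chart to the $k$-th. After rescaling the disc around $z_{jk}$ to unit size, this map is $\mc O(\eps_1)$-close to the identity in $C^3$. By a generating function and Gevrey cutoffs, it agrees on the half-size disc with the time $t_0$ map of a time-dependent Hamiltonian, which is compactly supported in the product of the disc with $(0,t_0)$ and is $\mc O(\eps_1)$ in $C^2$. Undoing the rescaling preserves this bound.

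Let $H$ be the sum of these Hamiltonians and $\alpha'=\alpha\pm H\,dt$, with the sign for which the Reeb orbits follow the Hamiltonian isotopy. The Reeb field of $\alpha'$ is $\mc O(\eps_1)$-close in $C^1$ to the geodesic field. It is Anosov by the cone criterion, whose constants are the same on all hyperbolic surfaces.

On the rectangle $|Mx-a_{jk}|<c'\eps_1/L$, $|y|<C\eps_1$ of the $j$-th chart, the first return map to the exit of the box is now
\begin{equation}\label{affine}
(x,y)\mapsto(Mx-a_{jk},\,y/M+b_{jk}),
\end{equation}
with values in the $k$-th chart. For $w\in\{1,\dots,L\}^\zz$, put $a_l=a_{w_lw_{l+1}}$ and $b_l=b_{w_lw_{l+1}}$. The unique orbit with itinerary $w$ is
\[x_l=\sum_{i\geq0}a_{l+i}M^{-i-1},\qquad y_l=\sum_{i\geq1}b_{l-i}M^{1-i}.\]
These orbits form a locally maximal set $\Omega$ which satisfies items 1 and 2.

The map \eqref{affine} pulls $x\,dy$ back to $x\,dy-a_{jk}M^{-1}dy$. In each chart, the restriction of $\alpha'$ to the section is $x\,dy$ plus an exact form. So the return time is $c_{jk}-a_{jk}y/M$ up to a coboundary, for some constants $c_{jk}$. For $n$-periodic $w$, we get
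\[T_w=\sum_{l=1}^n\Big(c_{w_lw_{l+1}}-\sum_{i\geq1}a_lb_{l-i}M^{-i}\Big).\]

\emph{Step 3: the exponential sum.} By the pigeonhole principle, there are arbitrarily large numbers $\omega=2\pi q^2(M^p-M^{p'})$, with integers $p>p'\geq0$, such that all $\omega c_{jk}$ are within $1/L$ of $2\pi\zz$. The numbers $q^2a_lb_{l'}$ are integers of size at most $q^2$. Therefore
\[-\omega T_w=\sum_e\phi_e(w)\mod2\pi,\]
where each $\phi_e$ depends on at most four positions in $\zz/n\zz$, and the terms involving any given position satisfy $\sum\|\phi_e\|_\infty\leq\eps_2:=C(1/L+q^2/M)$. Note that $\eps_2\to0$ as $L\to\infty$.

We finish with a classical cluster expansion, as in \cite{KP}. For a set $J$ of positions, let $\mc Z(J)$ be the mean over $w$ of the product of those $e^{i\phi_e}$ which involve only positions in $J$. We claim that $|\mc Z(J)|\geq\frac12|\mc Z(J\setminus l)|$ for $l\in J$. This implies item 3.

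Write $e^{i\phi_e}=1+(e^{i\phi_e}-1)$, expand, and group the terms according to the family $\mc C$ of factors connected to $l$ through shared positions. If $J_{\mc C}$ is the set of positions involved in $\mc C$, then
\[|\mc Z(J)-\mc Z(J\setminus l)|\leq\sum_{\mc C\neq\emptyset}|\mc Z(J\setminus J_{\mc C})|\prod_{e\in\mc C}\|\phi_e\|_\infty\leq|\mc Z(J\setminus l)|\sum_{\mc C\neq\emptyset}\prod_{e\in\mc C}16\|\phi_e\|_\infty,\]
by induction on $|J|$. Let $Y_i$ be the maximum over $l$ of the last sum, with the empty family included, restricted to families whose members are reached from $l$ in at most $i$ steps. Then $Y_0=1$ and $Y_{i+1}\leq\exp(16\eps_2Y_i^4)$. For small $\eps_2$ this gives $Y_i\leq\frac32$ for all $i$, and the claim follows.
\end{proof}

\subsection{Averaging out the other closed orbits}

\begin{proof}[Proof of Theorem \ref{th3}]
Since $F$ is continuous and non-increasing, there is $d\in(0,\frac12)$ with $F(d)>1-d$. Fix
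\[-F(d)<\sigma_1<\sigma_2<\sigma_3<\sigma_4<d-1,\]
and a function $\psi\in C_c^\infty((\sigma_3/\sigma_2,2))$ equal to $1$ near $1$. Apply Lemma \ref{horseshoe} with $L$ large.

Let $\chi_0\geq0$ be a $2$-Gevrey function which vanishes near $\Omega$ and equals $1$ outside a compact subset of an open isolating neighborhood of $\Omega$. For $t=(t_1,t_2)$ in a small disc, let $X_t$ be the Reeb field of
\[\alpha_t=e^{t_1\chi_0}(\alpha'+t_2\vartheta),\]
and put $V=-A\chi_0$. The orbit equivalence given by structural stability, its time change and the unstable bundle along it are smooth in $t$ for the $C^0$ topology \cite{LMM,Co}.

Measures on $\Omega$ have $\hks/\la\leq d$ and $\la=1+o(1)$ as $L\to\infty$. They are the only invariant measures with $\int\chi_0\,d\mu=0$. By upper semicontinuity of the entropy, $\mc B_F(X_0,V)<\sigma_1$ for $A$ large. By structural stability, $\mc B_F(X_t,V)<\sigma_1$ for all small $t$. Suppose, for a contradiction, that each $-X_t+V$ has only finitely many resonances in $\Re s\geq\sigma_1$.

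For a closed orbit $\gamma$ of $X_t$, with period $T_\gamma$, primitive period $T_\gamma^\#$ and linearized Poincar\'e map $\mc P_\gamma$, put
\[c_\gamma=\frac{T_\gamma^\#\,e^{\int_\gamma V}}{T_\gamma|\det(1-\mc P_\gamma)|},\qquad \zeta_t(s)=\exp\Big(-\sum_\gamma c_\gamma e^{-sT_\gamma}\Big).\]
As the data are $2$-Gevrey, $\zeta_t$ is entire of order at most $6$ and its zeros are the resonances; this is the weighted form of \cite[Theorem 1]{GJ}. By the Borel--Carath\'eodory inequality, $\log\zeta_t(s)=\mc O_t(|s|^7)$ for $\Re s\geq\sigma_2$ and $\Im s$ large.

For $\omega$ in the sequence of Lemma \ref{horseshoe}, let $n=\lceil\log\omega\rceil$ and $T=n\log M$. For $C$ large,
\[Y_\omega(t):=\sum_\gamma c_\gamma e^{-i\omega T_\gamma}\psi(T_\gamma/T)=-\frac1{2\pi i}\int_{\Re s=C}\log\zeta_t(s)\int_\rr e^{(s-i\omega)\tau}\psi(\tau/T)\,d\tau\,ds.\]
Move the part $|\Im s-\omega|\leq\omega/2$ of the contour to $\Re s=\sigma_2$. The remaining parts contribute $\mc O(\omega^{-\infty})$, because $T=\mc O(\log\omega)$. If $L$ is large, we get
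\[Y_\omega(t)=\mc O_t(\omega^7e^{\sigma_3T})=\mc O_t(e^{\sigma_4T}).\]
Each $Y_\omega$ is continuous, so by Baire's theorem this bound is uniform on some nonempty open set of parameters $t$. Let $\phi$ be a smooth function of integral $1$ with compact support in this set. Then
\begin{equation}\label{avg}
\int\phi(t)\,e^{i\omega nt_2}\,Y_\omega(t)\,dt=\mc O(e^{\sigma_4T}).
\end{equation}

We compute the left-hand side orbit by orbit. The number of contributing orbits and their weights are bounded by a power of $\omega$. By the smooth dependence recalled above, each $t$-derivative of $T_\gamma$ and of $\log c_\gamma$ is $\mc O(T)$, uniformly in $\gamma$.

Closed Reeb orbits are critical points of the action, so $\partial_{t_1}T_\gamma=\int_\gamma\chi_0$. For $\gamma\not\subset\Omega$ this is bounded below by a positive constant. Integration by parts in $t_1$ shows that these orbits contribute $\mc O(\omega^{-\infty})$ in total.

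An orbit in $\Omega$ coded by a word $w$ of length $n'$ has period $T_w+n't_2$ and a weight independent of $t$. Integration by parts in $t_2$ removes those with $n'\neq n$. For $n'=n$ we have $\psi(T_\gamma/T)=1$. So the left-hand side of \eqref{avg} equals
\[\frac1{nM^n(1-M^{-n})^2}\sum_{|w|=n}e^{-i\omega T_w}+\mc O(\omega^{-\infty}).\]
The first term has modulus at least $n^{-1}(L/2M)^n$. Since $\log(L/2M)/\log M$ tends to $d-1>\sigma_4$ as $L\to\infty$, this contradicts \eqref{avg}.
\end{proof}

\appendix
\section{The Heisenberg calculus}\label{app}

We first construct the charts \eqref{chart}. Given a frame $(e_1,e_2)$ of $\ker\alpha_x$ with $d\alpha(e_1,e_2)=1$, the map $z\mapsto\exp_x(z_1e_1+z_2e_2)$ pulls $d\alpha$ back to $a(z)dz_1\wedge dz_2$, with $a(0)=1$. Let $\iota$ be this map written in the coordinates $w_1=\int_0^{z_1}a(z',z_2)dz'$, $w_2=z_2$. Then $\iota^*\alpha=\frac12(w_1dw_2-w_2dw_1)+dS$, with $S(0)=0$ and $dS(0)=0$. We set $\kappa_x(w)=\varphi_{w_3-S(w_1,w_2)}(\iota(w_1,w_2))$.

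\begin{proof}[Proof of Proposition \ref{calc}]
Let $\Theta$ be a local diffeomorphism of $\rr^3$ which fixes $0$, preserves $\alpha_0$, is bounded in $C^2$ and has $d\Theta(0)=1+\mc O(a)$. Then
\begin{equation}\label{strict}
\Theta(w)-w=(\mc O(a^2),\mc O(a^2),\mc O(a^3))\qquad\text{for }|w|\leq a.
\end{equation}
Indeed, $\Theta$ preserves the Reeb field $\partial_{w_3}$, so $\Theta(w)=(\Theta'(w_1,w_2),w_3+S(w_1,w_2))$. The bound for $\Theta'$ is Taylor's formula, and $\Theta^*\alpha_0=\alpha_0$ then gives $dS=\mc O(a^2)$.

1 and 2. Put $w\wedge w'=w_1w_2'-w_2w_1'$. The translations $w'\mapsto w+w'-\frac12(w\wedge w')e_3$ preserve $\alpha_0$. Fix $o\in\M$ and let $x=\kappa_o(\sqrt hw)$, with $|w|\leq10R^2$. The frame is uniformly Lipschitz, so \eqref{strict} applies, with $a=CR^2\sqrt h$, to $\kappa_o^{-1}\kappa_x$ composed with a translation. For $|w'|\leq3R^2$, the point $w''=h^{-1/2}\kappa_o^{-1}\kappa_x(\sqrt hw')$ therefore satisfies
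\[w''=w+w'-\tfrac{\sqrt h}2(w\wedge w')e_3+R^C\big(\mc O(\sqrt h),\mc O(\sqrt h),\mc O(h)\big),\]
and the map $w'\mapsto w''$ preserves volume.

Represent $v$ near $o$, isometrically, by $\tilde v(w)=h^{3/4}e^{-iw_3/\sqrt h}v(\kappa_o(\sqrt hw))$. In this representation, the kernel of $\Op(A)$ in the variables $(w,w'')$ differs by $\mc O(R^C\sqrt h)$ from that of
\[\tilde v\mapsto\int k_A(o,w')\,e^{-\frac i2w\wedge w'}\,\tilde v(w+w')\,dw'=\int k_A(o,w')\,e^{iw'\cdot\tilde Z}\tilde v\,dw',\]
where $\tilde Z=(D_{w_1}+\frac12w_2,\,D_{w_2}-\frac12w_1,\,D_{w_3})$. The region $|w'|\geq R^2$ contributes $\mc O(h^\infty)$ in norm. By Schur's test, the two operators differ by $\mc O(R^C\sqrt h)$ in norm on $|w|\leq10R^2$.

We have $[\tilde Z_1,\tilde Z_2]=i=[D_y,-y]$, and $\tilde Z_3$ commutes with both. By the Stone--von Neumann theorem, a unitary map independent of $A$ turns the model operator into $\int^\oplus A(o,\tau)\otimes1\,d\tau$. The model operators thus have norm $\sup_\tau\|A(o,\tau)\|$ and compose like their symbols. Items 1 and 2 follow on covering $\M$ by sets $\kappa_o(\{|w|\leq R^2\sqrt h\})$ whose tenfold enlargements have bounded overlap. The commutator bound is immediate from Schur's test.

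3. Let $x'=\varphi_{-t}x$ and $\Lambda=\Lambda_t(x')$. The map $\Theta={\rm diag}(\Lambda,\Lambda^{-1},1)\circ\kappa_{x'}^{-1}\varphi_{-t}\kappa_x$ preserves $\alpha_0$ and has $d\Theta(0)=1+\mc O(\rho)$. By \eqref{strict} and the same comparison of kernels, $\varphi_t^*\Op(A)\varphi_{-t}^*\equiv\Op(A')$, where $k_{A'}(x',w)=k_A(\Lambda w_1,\Lambda^{-1}w_2,w_3)$. Since $\mc D_\Lambda^{-1}Z\mc D_\Lambda=(\Lambda^{-1}D_y,-\Lambda y,\tau)$, we have $A'=\mc D_\Lambda^{-1}A\mc D_\Lambda$.

4. Modulo a smoothing operator of size $\mc O(h^\infty)$, and with a fixed cutoff near $w=0$ understood,
\[\Op(b_R)v(x)=(2\pi h)^{-3}\iint e^{-i\zeta\cdot w/h}\,b\Big(\frac{\zeta-e_3}\rho\Big)\,v(\kappa_x(w))\,dw\,d\zeta.\]
In local coordinates, write $\kappa_x^{-1}(x')=G(x,x')(x'-x)$. The derivatives of $G$ of order $k\geq1$ are $\mc O(\rho^{1-k})$. The substitutions $x'=\kappa_x(w)$ and $\xi=G^T\zeta$ produce the standard phase $(x-x')\cdot\xi$. The amplitude is $b((G^{-T}\xi-e_3)/\rho)$ times a Jacobian, and it loses at most $\rho^{-1}\leq h^{-\delta}$ per derivative. On the diagonal, $G^{-T}\xi-e_3=\eta+\mc O(\rho|\eta|)$. The claim follows from the asymptotic expansion of the full symbol, since the same formula with $b=1$ gives the identity.
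\end{proof}

\end{document}
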